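# Simplices in sets of positive density: the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every measurable planar set of positive upper density contains a congruent copy of every sufficiently large dilate of any nondegenerate triangle. The same holds for $d$-dimensional simplices in $\mathbb R^d$ for all $d\ge2$. This removes the extra dimension from Bourgain's simplex theorem of 1986. We also prove a finite-field version, with a power saving, for $d$-simplices in $\mathbb F_q^d$ when $d\ge3$.

## 1. Introduction

Hart, Iosevich, Koh, Senger and Uriarte-Tuero [15] showed that large subsets of $\mathbb F_q^d$ contain configurations with $n$ prescribed nonzero distances when $d>n$. For a $k$-simplex, meaning $k+1$ affinely independent points, this is the range $d>\binom{k+1}2$ of Hart and Iosevich [14]. These results are finite-field models of a theorem of Bourgain. In both settings the basic question is how many dimensions are needed. The least possible answer is $d=k$.

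**Previous results in $\mathbb R^d$.** Let $E$ be measurable, with positive upper Banach density
$$\alpha=\limsup_{R\to\infty}\ \sup_x R^{-d}\,|E\cap(x+[0,R]^d)|.$$

- For $d=2$, the set $E$ realizes all large distances (Furstenberg–Katznelson–Weiss [11], Falconer–Marstrand [10]).
- Bourgain [4] proved that $E$ contains congruent copies of all large dilates of any $k$-simplex when $d\ge k+1$. Lyall and Magyar [18] gave another proof and extensions to products.
- The conclusion fails in every dimension for collinear triples (Bourgain [4], Graham [13]).
- Without the extra dimension, all large dilates were known to occur in every $\varepsilon$-neighbourhood of $E$. This is due to [11] for triangles and to Ziegler [22] in general.

The exact problem for $d=k\ge2$ is recorded as open in [16, §1.1]. To my knowledge it has remained open for every such $d$.

**Previous results in $\mathbb F_q^d$.** Parshall [19] found every full-rank $k$-simplex in large sets when $d>k$. For $d=k$, a positive proportion of the congruence classes was known to occur [3, 7, 8]. See [21] for recent positive-proportion results with $k<d$.

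### New results

**Theorem 1.** *Let $d\ge2$ and let $v_0,\dots,v_d\in\mathbb R^d$ be affinely independent. Let $E\subset\mathbb R^d$ be measurable, with upper Banach density $\alpha>0$. For every sufficiently large $\lambda$ there are $x\in\mathbb R^d$ and $U\in SO(d)$ such that $x+\lambda Uv_i\in E$ for all $i$.*

*More precisely, there are cubes $Q_n$, with sides tending to infinity, such that*
$$\liminf_{\lambda\to\infty}\liminf_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}\int_{SO(d)}\prod_{i=0}^d1_E\big(x+\lambda U(v_i-v_0)\big)\,dU\,dx\ \ge\ c(\alpha)>0.$$
*For $d\ge3$ one may take $c(\alpha)=\alpha^{d+1}$.*

The dimension is optimal, and the statement is false for $d=1$. Together with [13], the theorem shows that a three-point set has this property in the plane if and only if it is not collinear.

The main step is the following estimate. Identify $\mathbb R^2$ with $\mathbb C$, and let $\sigma$ be normalized arc length on $S^1$.

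**Theorem 2.** *Let $(v_0,v_1,v_2)$ range over a compact set of noncollinear triples. There are $c,C>0$ with the following property. If $|f_0|,|f_1|,|f_2|\le1$ and $f_0$ is supported in a unit square, then*
$$N(\lambda)=\iint\prod_{j=0}^2f_j(x+\lambda uv_j)\,d\sigma(u)\,dx$$
*satisfies $|N(\lambda)-N(\lambda')|\le C|\lambda-\lambda'|^c$ for $\lambda,\lambda'\in[\frac12,2]$.*

No regularity of the $f_j$ is assumed. For the triple $(0,1,2)$ the estimate fails for quadratic phases, because $|x|^2-2|x+w|^2+|x+2w|^2=2|w|^2$.

Our last result is in the setting of [15].

**Theorem 3.** *Let $q$ be odd, let $d\ge3$, and let $v_0,\dots,v_d\in\mathbb F_q^d$ be affinely independent. If $d=3$, assume that each pair of opposite edge vectors spans a plane on which the dot product is nondegenerate. If $E\subset\mathbb F_q^d$ has size $\alpha q^d$, then the proportion of $g\in\mathbb F_q^d\rtimes SO_d(\mathbb F_q)$ with $gv_0,\dots,gv_d\in E$ is*
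$$\alpha^{d+1}+O_d\big(q^{-1/(2d(d+1))}\big).$$

Triangles in $\mathbb F_q^2$ are not covered, since our planar argument uses small scales.

**Method.** Sections 2 and 3 show that a counterexample to Theorem 2 may be taken to consist of locally linear phases. Their frequencies satisfy an approximate functional equation on a large set. Section 4 shows that solutions of this equation are approximately semialgebraic. The equation can then be differentiated, which gives a contradiction.

The reduction to a sublevel set problem by local linearization follows the strategy of Christ, Durcik and Roos [5]. We use dual functions as in Peluse and Prendiville [20], and compare exact and thickened counts as in [4, 6].

**Notation.** We write $e(t)=e^{2\pi it}$ and $\langle z,w\rangle=\operatorname{Re}z\bar w$. All functions and sets may be taken to be Borel.

## 2. An inverse theorem for rotated products

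Fix $c_0>0$ and an angle $\gamma$ with $|\sin2\gamma|\ge c_0$. Put $\ell_\theta(y)=\langle y,e^{i\theta}\rangle$. A *$\theta$-product* is a function $a(\ell_\theta y)\,b(\ell_{\theta+\gamma}y)$, where $a,b$ are bounded by $1$ and supported in $[-2,2]$. Let $\|F\|_\theta$ be the supremum of $|\int FG|$ over $\theta$-products $G$.

**Lemma 4.** *Let $|F|\le1$ be supported in $[-1,1]^2$, and let $0<\kappa<\frac12$. If $\int_0^{2\pi}\|F\|_\theta\,d\theta\ge\kappa$, then $\|\widehat F\|_\infty\ge\kappa^C$, where $C=C(c_0)$.*

*Proof.* The constant $C$ may change from line to line. We first prove the following.

**Claim.** If $G_\theta$ is a measurable family of $\theta$-products with factors $a_\theta,b_\theta$, and $\int|\int FG_\theta|\,d\theta\ge\kappa$, then $\int\|\widehat{a_\theta}\|_\infty\,d\theta\ge\kappa^C$. The same holds for $b_\theta$.

By Cauchy–Schwarz, $\int|\int G_\phi\overline{G_\theta}|\,d\theta\gtrsim\kappa^2$ for a set of $\phi$ of measure $\gtrsim\kappa^2$. Fix such a $\phi$, rotate so that $\phi=0$, and write $a,b$ for its factors. Set
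$$U_a(h,k)=\int a(p)\,\overline{a(p+h)}\,\overline{a(p+k)}\,a(p+h+k)\,dp.$$
This function is bounded and supported in $[-4,4]^2$.

The factors of $G_\theta$ are constant in the directions $ie^{i\theta}$ and $ie^{i(\theta+\gamma)}$. Applying Cauchy–Schwarz in these two directions gives
$$\Big|\int G_0\overline{G_\theta}\Big|^4\lesssim\frac1{|\sin\theta\sin(\theta+\gamma)|}\iint U_a(h,k)\,U_b(mh,m'k)\,dh\,dk,$$
where
$$m=\frac{\sin(\theta-\gamma)}{\sin\theta},\qquad m'=\frac{\sin\theta}{\sin(\theta+\gamma)}=\frac1{2\cos\gamma-m}.$$
In particular, the double integral is nonnegative.

Discard those $\theta$ within a small multiple of $\kappa^2$ of a zero of $\sin\theta$ or $\sin(\theta\pm\gamma)$. Changing variables, we find an interval $I$, on which $\kappa^C\le|m|,|m'|\le\kappa^{-C}$, such that
$$\int_I|mm'|^{1/2}\iint U_a(h,k)\,U_b(mh,m'k)\,dh\,dk\,dm\ge\kappa^C.$$

Restrict $(h,k)$ to a suitable quadrant. Put $z=(\log|h|,\log|k|)$ and $V_a(z)=|hk|^{1/2}U_a(h,k)$. Define $V_b$ in the same way on the quadrant containing $(mh,m'k)$. Both functions are bounded in $L^1\cap L^2$, and
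$$\Big|\int_I\int V_a(z)V_b(z+\Gamma(m))\,dz\,dm\Big|\ge\kappa^C,\qquad \Gamma(m)=(\log|m|,\log|m'|).$$

We have $\det(\Gamma',\Gamma'')=2(mm')^2\cos\gamma$, and $\Gamma'$ is rational. Van der Corput's lemma therefore gives
$$\Big|\int_Ie(\xi\cdot\Gamma(m))\,dm\Big|\le\kappa^{-C}(1+|\xi|)^{-1/2}.$$
By Plancherel, $\kappa^C\le R^2\|\widehat{V_a}\|_\infty+R^{-1/2}$ for all $R\ge1$. Hence $\|\widehat{V_a}\|_\infty\ge\kappa^C$.

Now $\widehat{V_a}(\xi)$ is the integral over the quadrant of
$$U_a(h,k)\,|h|^{-1/2-2\pi i\xi_1}|k|^{-1/2-2\pi i\xi_2}.$$
The region $\min(|h|,|k|)<\nu$ contributes $O(\nu^{1/2})$. On the rest, expand $U_a$ and fix $p$. The integral then has the form $\iint a(p+h+k)w_1(h)w_2(k)\,dh\,dk$, which is at most $\|\widehat a\|_\infty\|w_1\|_2\|w_2\|_2\lesssim\nu^{-1}\|\widehat a\|_\infty$. Taking $\nu$ to be a large power of $\kappa$ gives $\|\widehat a\|_\infty\ge\kappa^C$. The argument for $b$ is identical. This proves the Claim.

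To prove the lemma, choose $G_\theta$ measurably so as to nearly attain $\|F\|_\theta$. Write $\int FG_\theta=\int a_\theta D_\theta$, where $D_\theta$ is obtained by integrating $F\cdot b_\theta(\ell_{\theta+\gamma})$ along the level lines of $\ell_\theta$. By Cauchy–Schwarz, we may replace $a_\theta$ by a constant multiple of $\overline{D_\theta}$ at a polynomial cost in $\kappa$.

The Claim now says that $D_\theta$ has a large Fourier coefficient on average. So we may instead take $a_\theta$ to be a character on $[-2,2]$. Repeating this for $b_\theta$ gives a large Fourier coefficient of $F$. ∎

## 3. Reduction of Theorem 2 to a functional equation

The next proposition is proved in Section 4.

**Proposition 5.** *Let $\epsilon\to0$ along a sequence, and let all the following data depend on $\epsilon$. Let $(v_0,v_1,v_2)=(0,1,\omega)$, where $\omega\to\omega_\infty$ and $\omega_\infty^2\notin\mathbb R$. Let each of $\eta_0,\eta_1,\eta_2:\mathbb C\to\mathbb C$ be constant on the cells of some square grid of side $\epsilon^{5+o(1)}$. Put*
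$$r(x,u)=\langle\eta_1(x+u)-\eta_0(x),u\rangle.$$
*There are no uniformly bounded sets $\Omega\subset\mathbb C\times S^1$ of measure at least $\epsilon^{o(1)}$ on which, uniformly, $\log|r|=o(\log(1/\epsilon))$ and*
$$|\eta_j(x+v_ju)-\eta_0(x)-\bar v_j\,r(x,u)\,u|\le\epsilon^{4-o(1)}\qquad(j=1,2).\tag{1}$$

Equation (1) says that the maps $\eta_j$ take many copies of the triangle to scaled mirror images of it.

*Proof of Theorem 2.* We may assume that all three $f_j$ are supported in a fixed bounded set. Fix a smooth probability density $\varphi$ supported in $[-1,1]$, and put $\psi(s)=\varphi(s)-2\varphi(2s)$. It suffices to prove, uniformly over compact sets of noncollinear triples, that
$$T(f_0,f_1,f_2):=\int N(1+\tau s)\psi(s)\,ds=O(\tau^c).\tag{2}$$
Indeed, $N$ is continuous. Absorbing $\lambda$ into the $v_j$ and summing (2) over dyadic scales shows that $N(\lambda)$ is within $O(\tau^c)$ of $\int N(\lambda(1+\tau s))\varphi(s)\,ds$. The latter function is $O(1/\tau)$-Lipschitz. Now take $\tau$ comparable to $|\lambda-\lambda'|^{1/2}$.

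Suppose that (2) fails for every $c>0$. Then there is a sequence of examples with $\tau=\epsilon^9\to0$ and $|T|\ge\epsilon^{o(1)}$. Call a quantity *large* if its modulus is at least $\epsilon^{o(1)}$.

Relabel and rescale so that the triple is $(0,1,\omega)$, with $[0,1]$ a longest side. Pass to a subsequence on which $\omega$ converges. The limiting triangle has acute angles at $v_0$ and $v_1$, so $\omega_\infty^2\notin\mathbb R$.

For $|t|\le\epsilon^5$ we have
$$T=\iiint\prod_jf_j\big(x+(1+\tau s+it)uv_j\big)\psi(s)\,ds\,d\sigma(u)\,dx+O(\epsilon).\tag{3}$$
To see this, note that the integral equals $\int N(|1+\tau s+it|)\psi(s)\,ds$. Also $|1+\tau s+it|=1+\tau s'$, where $s'=s+O(\epsilon)$ and $ds'/ds=1+O(\epsilon)$.

A *local phase* is a function with uniformly bounded support that equals $c_Qe(\langle\xi_Q,x\rangle)$, with $|c_Q|\le1$, on each cell $Q$ of a square grid of side $\epsilon^{5+o(1)}$. By averaging over translates of the grid, $f$ has a large inner product with a local phase whenever
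$$\int\sup_\xi\Big|\int_{[-1,1]^2}f(x+\rho y)e(\langle\xi,y\rangle)\,dy\Big|\,dx\quad\text{is large for some }\rho=\epsilon^{5+o(1)}.\tag{4}$$
Below, $\kappa$ denotes a sufficiently small constant multiple of the current value of $|T|$.

**Step 1. If $T$ is large, then $f_0$ and $f_1$ satisfy (4).**

Average (3) over $t\in[0,\epsilon^5]$. For fixed $s$ and $u=e^{i\theta}$, the inner integral has the form
$$J=\int\!\!\int_0^1f_0(x)g_1(x+ta_1)g_2(x+ta_2)\,dt\,dx,\qquad a_j=i\epsilon^5uv_j,\quad |g_j|\le1.$$
Substitute $(x,t)\mapsto(x+t_1a_1+t_2a_2,\ t-t_1-t_2)$ and average over $t_1,t_2\in[0,\kappa]$. Restoring the range of $t$ costs $O(\kappa)$. The factor $g_1$ is now independent of $t_1$, and $g_2$ is independent of $t_2$. Thus, with $\gamma=\arg\omega$,
$$|J|\lesssim\kappa+\kappa^{-2}\int\|F_x\|_\theta\,dx,\qquad F_x(y)=f_0(x+\epsilon^5y)1_{[-1,1]^2}(y).$$
Integrating in $\theta$ and applying Lemma 4 gives (4) for $f_0$. The same argument applies at the acute vertex $v_1$.

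**Step 2. All three functions may be taken to be local phases.**

Write $T=\int f_0D$. The function $D$ is bounded and has bounded support, and $T(\bar D,f_1,f_2)=\|D\|_2^2$ is large. By Step 1, $\bar D$ has a large inner product with a local phase. Equivalently, $T$ remains large when $f_0$ is replaced by a suitable local phase. Do the same for $f_1$.

Now let $\rho$ be $\kappa$ times the smaller of their two grid sides. Replace $x$ by $x+\rho y$ and average over $y\in[-1,1]^2$. Outside a set of measure $O(\kappa)$, the arguments of $f_0$ and $f_1$ each stay in one cell, so the product of these two factors is a multiple of a character in $y$. Hence any $f_2$ for which $T$ is large satisfies (4). The same duality argument replaces $f_2$ by a local phase.

**Step 3. The equation for the frequencies.**

Let $\xi_j(y)$ be the frequency of $f_j$ on the cell containing $y$. Let $\rho$ be $\kappa$ times the minimum of $\epsilon^5$ and the three grid sides. In (3), replace $x$ by $x+h$ and average over $h\in[0,\rho]^2$ and $t\in[0,\rho]$.

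For $(x,u)$ outside a set of measure $O(\kappa)$, the $j$th argument stays in the cell of $x+v_ju$. Write $\xi_j=\xi_j(x+v_ju)$ and $\zeta=\xi_1+\bar\omega\xi_2$. The integral over $h,t,s$ then has modulus at most
$$\big|\mathbb E_h\,e(\langle\xi_0+\xi_1+\xi_2,h\rangle)\big|\cdot\big|\mathbb E_t\,e(t\langle\zeta,iu\rangle)\big|\cdot\big|\widehat\psi(\tau\langle\zeta,u\rangle)\big|.$$
All three factors must be large on a bounded set $\Omega$ of large measure. Since $\int\psi=0$, we have $|\widehat\psi(r)|\lesssim\min(|r|,|r|^{-1})$. So on $\Omega$,
$$|\xi_0+\xi_1+\xi_2|+|\langle\zeta,iu\rangle|\le\epsilon^{-5-o(1)},$$
and $r_*=\tau\langle\zeta,u\rangle$ satisfies $\log|r_*|=o(\log(1/\epsilon))$.

Define
$$\eta_0=\tau\bar\omega\,\xi_0,\qquad\eta_1=\tau(1-\bar\omega)\,\xi_1,\qquad\eta_2=\tau\bar\omega(\bar\omega-1)\,\xi_2.$$
For $j=1,2$, direct calculation gives
$$\eta_j-\eta_0=\bar v_j\tau\zeta-\tau\bar\omega(\xi_0+\xi_1+\xi_2)=\bar v_jr_*u+O(\epsilon^{4-o(1)}).$$
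In particular $r=r_*+O(\epsilon^{4-o(1)})$. This contradicts Proposition 5. ∎

## 4. Proof of Proposition 5

### 4.1. Generic random points

All random variables depend on $\epsilon$. "With high probability" means with probability tending to $1$. Write $X\prec Y$, or $X=O_\prec(Y)$, if for every fixed $c>0$ we have $|X|\le\epsilon^{-c}|Y|$ with high probability.

A random vector $Z\in\mathbb R^n$ is *generic* if $Z\prec1$ and $\mathbb P(Z\in B_\epsilon)\to0$ whenever $|B_\epsilon|\le\epsilon^c$ for a fixed $c>0$. Points of $S^1$ are identified with their angles.

A *copy of $Z$ over $W$* has the same conditional law as $Z$ given $W$, and is conditionally independent of $Z$ given $W$. Every estimate satisfied by $(W,Z)$ also holds for the copy.

A *$W$-tame function* is a function $z\mapsto F(\pi(W),z)$, where $F$ is semialgebraic and independent of $\epsilon$. Here $\pi$ is an arbitrary Borel map, which may depend on $\epsilon$ and need not be bounded. Tame functions are closed under algebraic operations, composition and differentiation. We set them equal to zero where they are undefined.

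We use two standard facts [9]. A tame function is $C^2$ outside a closed null set. On each line, it is continuous and monotone on each of a bounded number of pieces.

**Lemma 6.**

(a) *Subvectors of generic vectors are generic. Suppose $Z$ is generic and $\Phi(Z)\prec1$. Then $\Phi(Z)$ is generic if $\Phi$ preserves measure, or if $\Phi$ is a boundedly-many-to-one $C^1$ map with $1\prec\det D\Phi(Z)$.*

(b) *Let $(W,Z)$ be generic. Let $P$ be a polynomial or trigonometric polynomial of bounded degree whose coefficients are functions of $W$. Then every coefficient is $\prec P(Z)$. In particular, by (a), fixed birational maps preserve genericity.*

(c) *If $(W,Z_1)$ and $(W,Z_2)$ are generic, and $Z_1,Z_2$ are conditionally independent given $W$, then $(W,Z_1,Z_2)$ is generic.*

(d) *Let $(W,\theta)$ be generic, with $\theta$ real, and let $0<\delta\le1$. If $\theta'$ is a copy of $\theta$ over $(W,\lfloor\theta/\delta\rfloor)$, then $(W,\theta,(\theta-\theta')/\delta)$ is generic.*

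(e) *If $(W,Z)$ is generic, $F$ is $W$-tame and $F(Z)\prec\epsilon$, then the first and second derivatives of $F$ at $Z$ are $\prec\epsilon$.*

*Proof.* We may always restrict the variables to a box of side $\epsilon^{-c'}$, with $c'>0$ as small as we wish. Part (a) follows from Fubini and change of variables. Part (b) follows from Fubini and the standard sublevel bound: if the largest coefficient of $P$ has modulus $1$, then $\{|P|\le t\}$ has measure $O(M^{O(1)}t^{c_1})$ in $[-M,M]^n$, for some $c_1>0$.

For (c), let $|B|\le\epsilon^c$. Since $(W,Z_1)$ is generic, the section $B_{W,Z_1}$ has measure at most $\epsilon^{c/2}$ with high probability. Realize $Z_1$ as $\phi(W,U)$, with $U$ independent of $(W,Z_2)$. For each value of $U$, the set
$$\{(w,z):z\in B_{w,\phi(w,U)},\ |B_{w,\phi(w,U)}|\le\epsilon^{c/2}\}$$
has measure at most $\epsilon^{c/4}$ in our box. So $(W,Z_2)$ avoids it with high probability. This is uniform in $U$, because the definition of genericity allows any sequence of sets.

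For (d), write $\theta=\delta(n+z)$ and $\theta'=\delta(n+z')$, with $n\in\mathbb Z$ and $z,z'\in[0,1)$. Take an independent uniform $U\in[0,1)$. Then $(W,\theta,U)$ is generic. Exchanging $z$ and $U$ preserves measure, so $(W,\delta(n+U),z)$ is generic. By (c) we may append $z'$. Now exchange back and apply (a).

For (e), we may assume $F$ is real. By piecewise monotonicity, the set where $|F|\le\epsilon^{1-c}$ and $|\partial_iF|>\epsilon^{1-2c}$ meets each line in the $i$th direction in measure $O(\epsilon^c)$. So $(W,Z)$ avoids it with high probability. Apply the same argument to $\partial_iF$ for the second derivatives. ∎

Suppose now that the sets $\Omega$ of Proposition 5 exist. After passing to subsets and a subsequence, we may assume that $u$ lies in a fixed quarter of the circle. A uniform random point $(x,u)$ of $\Omega$ is generic, and
$$1\prec r(x,u)\prec1,\qquad\eta_j(x+v_ju)=\eta_0(x)+\bar v_jr(x,u)u+O_\prec(\epsilon^4).\tag{5}$$
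We shall deduce that $r\prec\epsilon$, which is a contradiction. Put
$$\delta=\epsilon^3,\qquad\beta_j=v_j/\bar v_j\quad(j=1,2).$$
Then $\beta_1=1$, and $\operatorname{Im}\beta_2$ is bounded away from zero.

### 4.2. The function $r$ is approximately tame in $u$

**A relation between nearby points.** Fix $j\in\{1,2\}$ and put $a=x+v_ju$. Let $w$ be a copy of $u$ over $a$ and the $\delta$-arc containing $u$, as in Lemma 6(d). Write $u=we^{i\delta t}$, with $|t|\le1$. Then $(x,w,t)$ is generic. With $x'=a-v_jw$, the pair $(x',w)$ has the same law as $(x,u)$. Put
$$z=-itv_jw,\qquad y=x-\delta z.$$

Then $y=x'+O(\epsilon^6)$. The grids have side $\epsilon^{5+o(1)}$, so with high probability $\eta_l(y+v_lw)=\eta_l(x'+v_lw)$ for $l=0,1,2$. Thus $(y,w)$ is also a generic pair satisfying (5).

Comparing the two expressions for $\eta_j(a)$ gives
$$\eta_0(x)-\eta_0(y)=\bar v_j\big(r(y,w)w-r(x,u)u\big)+O_\prec(\epsilon^4).$$
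In particular the left side is $\prec1$. Divide by $\bar v_ju$ and take imaginary parts, which removes $r(x,u)$. Since $1/u=(1-i\delta t)/w+O(\delta^2)$, we obtain
$$\operatorname{Im}\frac{(\eta_0(x)-\eta_0(y))(1-i\delta t)}{\bar v_jw}=-\delta t\,r(y,w)+O_\prec(\epsilon^4).$$
Dividing by $-\delta t$, and using $1/t\prec1$, gives
$$r(y,w)=\operatorname{Re}\Big(c\,\frac{\eta_0(x)-\eta_0(y)}\delta\Big)+O_\prec(\epsilon),\qquad c=\frac{\beta_j(1-i\delta t)}z.\tag{6}$$

The pair $(x,z)$ is generic. Since $w$ lies in a fixed quarter circle, $z$ determines $(w,t)$ semialgebraically, and the line $\mathbb Rz$ already determines $w$.

**Three pencils of lines.** Perform this construction three times, conditionally independently given $x$, with $j=1,1,2$ respectively. Denote the results by $z_k,y_k,w_k,c_k$ for $k=1,2,3$. By Lemma 6(c), $(x,z_1,z_2,z_3)$ is generic. Put
$$Y=(y_1,\ z_1-z_2,\ z_1-z_3),$$
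and define real $p,q$ by $pz_1+qz_2+z_3=0$.

The vector $Y$ determines $y_1,y_2,y_3$, and $(p:q:1)$ are homogeneous barycentric coordinates of $x$ in this triangle. The vector $(Y,p,q)$ is generic, and it determines $x$ and all the $z_k$. Given $Y$, the lines $\mathbb Rz_1,\mathbb Rz_2,\mathbb Rz_3$ depend only on $q$, $p$ and $p/q$ respectively. Suppressing $Y$, we may therefore write
$$r(y_1,w_1)=R_1(q),\qquad r(y_2,w_2)=R_2(p),\qquad r(y_3,w_3)=R_3(p/q).$$

Write $c_3=gc_1+g'c_2$ with $g,g'$ real. These are $Y$-tame functions of $(p,q)$. By Lemma 6(b), $g,g'\prec1$ and
$$g=g_0+O_\prec(\delta),\qquad g_0=\frac{\operatorname{Im}(\beta_2z_2/z_3)}{\operatorname{Im}(z_2/z_1)}.$$
In the corresponding combination of the three relations (6), the term $\eta_0(x)$ cancels exactly. The values $\eta_0(y_k)$ are functions of $Y$. Hence
$$R_3(p/q)=g(p,q)R_1(q)+g'(p,q)R_2(p)+S(p,q)+O_\prec(\epsilon),\tag{7}$$
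where $S$ is $Y$-tame.

**Solving for $R_1$.** Take a copy of $(p,q)$ over $(Y,p/q)$. It has the form $(sp,sq)$, and $(Y,s,p,q)$ is generic. Subtracting the two instances of (7) gives
$$g(p,q)R_1(q)-g(sp,sq)R_1(sq)=S_1(q)+O_\prec(\epsilon).\tag{8}$$
Here $S_1$ is $(Y,s,p)$-tame, because $R_2(p)$ and $R_2(sp)$ now count as parameters.

Take a copy $\tilde p$ of $p$ over $(Y,s,q)$. Then $(Y,s,p,\tilde p,q)$ is generic. We get two instances of (8) in the same unknowns $R_1(q)$ and $R_1(sq)$. Up to sign and an error $O_\prec(\delta)$, their determinant is
$$D=g_0(p,q)\,g_0(s\tilde p,sq)-g_0(sp,sq)\,g_0(\tilde p,q).$$

This rational function is not identically zero when $\operatorname{Im}\beta_2\ne0$. Indeed, fix $Y,s,\tilde p,q$ in general position and let $p\to-1-q$. At $(p,q)$, the $z_k$ tend to infinity with fixed differences. Their ratios tend to $1$, so $|g_0(p,q)|\to\infty$. At $(sp,sq)$, the point $x$ tends to a finite point which is different from $y_3$ and not on the line $y_1y_2$. So $g_0(sp,sq)$ stays bounded, and $|D|\to\infty$.

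The denominator of $D$ is fixed. The coefficients of its numerator are continuous in $\beta_2$, which has a nonreal limit. Lemma 6(b) therefore gives $1\prec D$. By Cramer's rule, $R_1(q)$ equals a $(Y,s,p,\tilde p)$-tame function of $q$, up to $O_\prec(\epsilon)$.

Given $Y$, the slope of $w_1$ is an invertible fractional linear function of $q$, so we may use $w_1$ as a coordinate in place of $q$. Rename $(y_1,w_1)$ as $(x,u)$, and collect the remaining coordinates in $W$. We have obtained a generic vector $(x,u,W)$ satisfying (5) and
$$r(x,u)=R_{x,W}(u)+O_\prec(\epsilon),\qquad\text{where }R_{x,W}\text{ is }(x,W)\text{-tame}.\tag{9}$$

### 4.3. The functions $\eta_j$ are approximately tame

Put $a=x+u$, take a copy $(w,W')$ of $(u,W)$ over $a$, and put $x'=a-w$. The map $(a,u,w)\mapsto(x,x')$ has Jacobian $|\operatorname{Im}u\bar w|$. For distinct $u,w$ in our quarter circle it is injective, with a semialgebraic inverse. So $(x,x',W')$ is generic. By (5) and (9),
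$$\operatorname{Im}\big(\eta_0(x)\bar u\big)=\operatorname{Im}\big((\eta_0(x')+R_{x',W'}(w)\,w)\,\bar u\big)+O_\prec(\epsilon).$$
Both $u$ and the main term on the right are $(x',W')$-tame functions of $x$.

Take two conditionally independent copies of $(x',W')$ over $x$, and call the pair $W_0$. The corresponding directions satisfy $1\prec\operatorname{Im}u_1\bar u_2$. Solving the two linear equations gives
$$\eta_0(x)=H_0(x)+O_\prec(\epsilon),$$
where $H_0$ is $W_0$-tame. Take $W_0$ conditionally independent of the original $u$ given $x$. Then $(x,u,W_0)$ is generic.

Next let $j\in\{1,2\}$ and $a=x+v_ju$. By (5),
$$\operatorname{Im}\frac{\eta_j(a)}{\bar v_ju}=\operatorname{Im}\frac{H_0(a-v_ju)}{\bar v_ju}+O_\prec(\epsilon).$$
Take two conditionally independent copies of $(u,W_0)$ over $a$, and call the pair $W_j$. As before, $\eta_j(a)=H_j(a)+O_\prec(\epsilon)$, where $H_j$ is $W_j$-tame.

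Attach $W_1$ and $W_2$ in turn, each conditionally independent of the earlier variables given its own point $a$. Put $W_*=(W_0,W_1,W_2)$. By Lemma 6(c), $(x,u,W_*)$ is generic.

### 4.4. Differentiating the equation

Define the $W_*$-tame functions
$$R(x,u)=\langle H_1(x+u)-H_0(x),u\rangle,\qquad\Phi_j(x,u)=H_j(x+v_ju)-H_0(x)-\bar v_jR(x,u)u.$$
At our random point, $R-r\prec\epsilon$ and $\Phi_j\prec\epsilon$. By Lemma 6(e), the first and second derivatives of $\Phi_j$ are also $\prec\epsilon$ there.

Write $u=e^{i\theta}$, and let $\partial_h$ denote the derivative in $x$ in the direction $h$. Write $\partial_hH_0=Ah+B\bar h$, where $A$ and $B$ depend only on $(x,W_*)$. The real vector field
$$X_j=\partial_\theta-\partial_{iv_ju}$$
annihilates every function of $x+v_ju$. Therefore
$$\Psi_j:=\frac{X_j\Phi_j}{i\bar v_ju}=\beta_jA-B\bar u^2-R+iX_jR.\tag{10}$$
Both $\Psi_j$ and $X_j\Psi_j$ are $\prec\epsilon$. Since $R$ is real, it cancels in the combination
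$$\operatorname{Im}\Psi_j+X_j\operatorname{Re}\Psi_j=\operatorname{Im}(\beta_jA)-3\operatorname{Im}(B\bar u^2)-\partial_{iv_ju}\operatorname{Re}(\beta_jA-B\bar u^2).$$

The right side is a trigonometric polynomial in $\theta$ whose coefficients depend only on $(x,W_*)$. Its last term contains only the odd powers $u^{\pm1},u^{\pm3}$. Lemma 6(b), applied to the even coefficients, gives
$$B\prec\epsilon,\qquad\operatorname{Im}A\prec\epsilon,\qquad\operatorname{Im}(\beta_2A)\prec\epsilon.$$
Since $\operatorname{Im}\beta_2$ is bounded away from zero, $A\prec\epsilon$. The real part of (10) now gives $R\prec\epsilon$, and so $r\prec\epsilon$. This contradicts (5), and proves Proposition 5 and Theorem 2. ∎

## 5. Proof of Theorem 1

Take $v_0=0$. Choose cubes $Q_n$, with sides tending to infinity, in which the density of $E$ tends to $\alpha$.

### 5.1. The plane

Normalize the triangle to $(0,1,\omega)$, and put
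$$C_n(w)=\frac1{|Q_n|}\int_{Q_n}1_E(x)1_E(x+w)1_E(x+\omega w)\,dx,\qquad N_n(\lambda)=\int C_n(\lambda u)\,d\sigma(u).$$
Suppose the side of $Q_n$ is at least $\lambda$. Rescale by $\lambda$, cut into unit squares and apply Theorem 2. This gives
$$|N_n(\lambda')-N_n(\lambda)|\le Ct^c\qquad\text{for }\lambda\le\lambda'\le(1+t)\lambda,\quad 0<t\le1.\tag{11}$$

It remains to bound averages over thin annuli from below, independently of their relative thickness. We use Austin's theorem [2]. If $T,S$ are commuting probability-preserving $\mathbb Z^2$-actions and $F_1,F_2$ are bounded, then the averages of $T^kF_1\cdot S^kF_2$ along any Følner sequence converge in $L^2$. The limit does not depend on the sequence.

Push forward the uniform measure on $Q_n\times[0,1)^2$ under the map
$$(x,w)\mapsto\big(1_E(x+v_jw+k+\omega l)\big)_{j\in\{0,1,2\},\ k,l\in\mathbb Z[i]}.$$
Along a subsequence, these measures converge weakly to a measure $\mu$ that is invariant under the shifts $T^k$ and $S^l$. Let $F_j$ be the coordinate with index $(j,0,0)$. Then
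$$\lim_{n\to\infty}\int_{k+[0,1)^2}C_n(w)\,dw=\int F_0\cdot T^kF_1\cdot S^kF_2\,d\mu.$$
So there is a single number $L$ such that, for every fixed disc or annulus $B$,
$$\lim_{\lambda\to\infty}\limsup_{n\to\infty}\Big|\frac1{|\lambda B|}\int_{\lambda B}C_n(w)\,dw-L\Big|=0.\tag{12}$$

We now bound $L$ from below. By the Ajtai–Szemerédi theorem [1], there is $K=K(\alpha)$ such that every subset of $\{1,\dots,K\}^2$ of density at least $\alpha/2$ contains a corner $(a,b),(a+l,b),(a,b+l)$ with $l\ne0$.

Choose $x\in Q_n$ and $|w|\le\lambda$ uniformly at random. As $n\to\infty$, the set
$$\{(a,b)\in\{1,\dots,K\}^2:x+(a+b\omega)w\in E\}$$
has expected density $\alpha+o(1)$. So it contains a corner with probability at least $\alpha/2-o(1)$. There are at most $2K^3$ corners. The probability of a given one is the average of $C_n$ over the disc of radius $|l|\lambda$, up to $o(1)$. By (12), $L\ge\alpha/(4K^3)$.

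Finally, apply (12) to $B=\{1\le|w|\le1+t\}$ and use (11). We obtain
$$\liminf_{\lambda\to\infty}\liminf_{n\to\infty}N_n(\lambda)\ge L-Ct^c.$$
Letting $t\to0$ proves the planar case.

### 5.2. Dimensions $d\ge3$

For a matrix $M$ with columns $m_1,\dots,m_d$, put $m_0=0$ and
$$\mathcal N(M)=\int_{SO(d)}\int\prod_{i=0}^df_i(x+Um_i)\,dx\,dU.$$
Here $|f_i|\le1$ and $f_0$ is supported in a unit cube. Let $M_0$ have columns $v_1,\dots,v_d$. We claim that, uniformly in the $f_i$,
$$|\mathcal N(M)-\mathcal N(M_0)|\lesssim|M-M_0|^c.\tag{13}$$

Let $M$ be near $M_0$. Partition the vertices into three nonempty classes. Let $P$ be the orthogonal projection onto the plane perpendicular to all differences within classes. It maps the vertices onto three noncollinear points.

In $\mathcal N((I+tP)M)$, replace $U$ by $UR_\theta$, where $R_\theta$ rotates this plane, and average over $\theta$. Fix $U$ and the component of $U^{-1}x$ perpendicular to the plane, and multiply together the functions in each class. Theorem 2 then gives
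$$|\mathcal N((I+tP)M)-\mathcal N(M)|\lesssim|t|^c.\tag{14}$$

These projections $P$ span the symmetric matrices. To see this, take a partition into four classes, and let $H$ be the three-dimensional space perpendicular to the differences within classes. The vertices project onto a tetrahedron in $H$. Merging two classes gives $P=P_H-ee^T$, where $e$ is the unit direction of the corresponding edge.

The six matrices $ee^T$ form a basis of $\operatorname{Sym}(H)$, and $S\mapsto(\operatorname{tr}S)P_H-S$ is invertible on that space. So the span contains $\operatorname{Sym}(H)$. If $\{i\}$ and $\{j\}$ are classes, then $H$ contains the gradients $n_i,n_j$ of the corresponding barycentric coordinates. Hence the span contains every $n_in_j^T+n_jn_i^T$, and so all symmetric matrices.

By the inverse function theorem, every $M$ near $M_0$ is reached from $M_0$ by $d(d+1)/2$ moves of the form (14), each with $t=O(|M-M_0|)$, followed by a rotation. This proves (13).

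Now rescale by $\lambda$ and cut $Q_n$ into unit cubes as before. Average (13) over all $M$ with $|m_i-v_i|\le t$ for each $i$. Up to $O(t^c)$, the count in Theorem 1 becomes
$$\frac1{|Q_n|}\int_{Q_n}\int_{SO(d)}1_E(x)\prod_{i=1}^dg(x+\lambda Uv_i)\,dU\,dx,$$
where $g(y)$ is the density of $E$ in the ball $B(y,t\lambda)$.

By the definition of $\alpha$, we have $\sup g\le\alpha+o(1)$ as $\lambda\to\infty$. For fixed $\lambda$, the mean over $Q_n$ of any translate of $g$ tends to $\alpha$. So the mean of $|g-\alpha|$ tends to zero in the iterated limit, and the displayed expression tends to $\alpha^{d+1}$. Letting $t\to0$ completes the proof. ∎

## 6. Proof of Theorem 3

We show that rotations about one edge and about the opposite face generate the motion group. We then use the quasirandomness argument of [12].

Assume $q$ is large, and let $G=\mathbb F_q^d\rtimes SO_d(\mathbb F_q)$. Let $\mathbf G$ be the corresponding connected algebraic group, of dimension $n=d(d+1)/2$.

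**Reduction to an operator bound.** At most one vertex has all its edges isotropic. Indeed, by polarization, the difference of two such vertices would be orthogonal to all of $\mathbb F_q^d$.

Replace $1_E$ by $\alpha$ at one vertex after another, leaving the exceptional vertex until last. It then suffices to bound $\mathbb E_g\prod_if_i(gv_i)$ for real functions $|f_i|\le1$, assuming that $f_0$ has mean zero and that $e=v_1-v_0$ is not isotropic. Take $v_0=0$, and write
$$F(g)=f_0(gv_0)f_1(gv_1),\qquad F'(g)=\prod_{i\ge2}f_i(gv_i).$$
The Fourier decay of spheres [15, Lemma 3.1] gives $\mathbb EF=O(q^{-(d-1)/2})$.

Put $W=e^\perp$ and $H=SO(W)$. Let $\lambda_i$ be the barycentric coordinates, with gradients $n_i$. The affine vector field
$$X(y)=\lambda_0(y)n_1-\lambda_1(y)n_0$$
has skew linear part $S$, and vanishes at $v_2,\dots,v_d$. View $X$ as a $(d+1)\times(d+1)$ matrix. For all but at most $d$ values of $t$, the Cayley transform
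$$k(t)=(I+tX)(I-tX)^{-1}$$
is a rigid motion fixing $v_2,\dots,v_d$. Also $k(-t)=k(t)^{-1}$.

On $L^2(G)$, let $P$ be the average of the right translations by $H$, and let $B$ be the average of those by the $k(t)$. Both operators are self-adjoint, with $PF=F$ and $BF'=F'$. So it suffices to prove
$$\|BP\|\lesssim q^{-1/(4n)}\quad\text{on functions of mean zero.}\tag{15}$$

**Generation.** Over $\overline{\mathbb F}_q$, let $Y$ be the set of products $h\,k(t)k(t')\,h'$ with $h,h'\in SO(W)$. This set is irreducible, symmetric and contains the identity. So the closures of its powers increase until they stabilize, and the closure of $Y^n$ is a subgroup.

Its Lie algebra $\mathfrak l$ contains $\mathfrak{so}(W)$ and $X$, and is invariant under $SO(W)$. Decompose
$$\operatorname{Lie}\mathbf G=\mathfrak{so}(W)\oplus(e\wedge W)\oplus W\oplus\langle e\rangle,$$
where the last two summands are translations. Since $X(0)\cdot e=n_1\cdot e=1$, the last component of $X$ is nonzero.

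Subtract the first component of $X$, and average over the diagonal elements of $SO(W)$ in an orthogonal basis. These form a $2$-group with no nonzero fixed vector in $W$, so the translation $e$ lies in $\mathfrak l$. Bracketing with $X$ shows that $\mathfrak l$ contains the nonzero translation
$$w=Se=-n_0-n_1\in W.$$

The $SO(W)$-orbit of $w$ spans $W$. For $d\ge4$ this follows from irreducibility. For $d=3$ it holds because $w$ is normal to two opposite edges, and so is not isotropic. Thus $\mathfrak l$ contains all translations. It then contains $e\wedge w$, and hence $e\wedge W$. Therefore $Y^n$ is dense in $\mathbf G$.

**Mixing.** The operator $(PB^2P)^n$ averages right translations against the law $\mu$ of a product of $n$ independent words $h\,k(t)k(t')\,h'$. The product map is dominant, has a geometrically irreducible domain, and has degree bounded in terms of $d$. So its fibres have the expected dimension outside a proper subvariety of bounded degree.

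A variety of dimension $m$ and bounded degree has $O(q^m)$ rational points. It follows that $\mu=\mu_1+\mu_2$, where $0\le\mu_1\lesssim1/|G|$ and $\|\mu_2\|_1\lesssim1/q$. By Plancherel, every irreducible representation $\pi$ of $G$ satisfies
$$\|\pi(\mu)\|\lesssim(\dim\pi)^{-1/2}+q^{-1}.$$

If $\pi$ is nontrivial on translations, its dimension is at least the size of a nonzero orbit in $\mathbb F_q^d$, which is $\gtrsim q$. If it is nontrivial on the index-two subgroup $\Omega_d(q)\subset SO_d(\mathbb F_q)$, then $\dim\pi\gtrsim q$ by the Landazuri–Seitz bounds [17]. The only other nontrivial representation is the spinor norm character. It is nontrivial on $H$ because $\dim W\ge2$, so $P$ annihilates it.

Hence $\|BP\|^{2n}=\|(PB^2P)^n\|\lesssim q^{-1/2}$ on functions of mean zero. This is (15). ∎
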